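\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}

\begin{document}

\title[Non-gradient lattice gases without a spectral gap]{Equilibrium fluctuations of non-gradient lattice gases\\ without a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider reversible lattice gases on $\Z^d$ with local exchange rates, started from a Gibbs state. We assume neither the gradient condition nor a spectral gap, and the rates may vanish. Under an averaged mixing condition on the state and a connectivity condition on the rates, we prove that the density fluctuation field converges, in the diffusive scale, to the Ornstein-Uhlenbeck process with the Green-Kubo diffusion matrix. For the Kawasaki dynamics of the ferromagnetic Ising model, this covers every dimension and every non-critical plus or minus state, including the two phases that coexist at low temperature. It also covers the Kob-Andersen models at every density $\rho\in(0,1)$.
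\end{abstract}

\maketitle

\section{Introduction}

A basic problem for interacting particle systems is to derive the large scale evolution of the conserved quantities, and of their fluctuations, from the microscopic dynamics. For a reversible lattice gas in equilibrium the expected answer is classical, see \cite[Part II]{Spohn}. If the compressibility is finite, the density fluctuations should converge to an Ornstein-Uhlenbeck (OU) process whose diffusion matrix is given by the Green-Kubo formula. The available proofs require that the current be a discrete gradient, or that the dynamics in a box of side $\ell$ have a spectral gap of order $\ell^{-2}$. Some of the most studied lattice gases have neither property.

In this paper we prove the prediction without these two assumptions. Particles live on $\Z^d$, at most one per site, and the contents of two neighbouring sites are exchanged at a rate that depends on the nearby configuration. We have two examples in mind. The first is the Kawasaki dynamics of the Ising model, for instance with Metropolis rates. At low temperature, the diffusive bound on its spectral gap does not hold uniformly in the density, see \cite{CCM}. The second is the Kob-Andersen model of glassy dynamics \cite{KA}, in which a particle moves only if it has enough empty neighbours before and after the jump. Because of blocked configurations, its spectral gap in a closed box vanishes at high density.

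For gradient systems, equilibrium fluctuations go back to \cite{BR,DPSW}. Non-gradient systems are treated by the method of Varadhan \cite{Var} and Quastel \cite{Qua}, which gave the OU limit for product measures in \cite{Lu,Chang,Fun}. Varadhan and Yau \cite{VY} extended the method to Gibbs measures and obtained the hydrodynamic limit. They work under a uniform mixing condition, which provides the spectral gap of \cite{LY} and excludes phase transitions. The gap is also a hypothesis in the abstract version of the method \cite{BS}. More recently, homogenization techniques have given rates of convergence and higher order fields \cite{GMN,FGW,GZ}, for non-degenerate rates and Bernoulli or Poisson reference measures. For the Kob-Andersen model, ergodicity at all densities was shown in \cite{TBF}, and diffusive relaxation in a box with reservoirs in \cite{MST}. Shapira \cite{Sha} derived the hydrodynamic limit when the constraint is softened; see also \cite{Sha2} for a dual variational formula for the diffusion coefficient. To our knowledge, the equilibrium fluctuations were open both for the non-gradient Kawasaki dynamics in the low temperature phases and for the Kob-Andersen model with its hard constraint. We obtain both from one general theorem.

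Franco, Gon\c calves and Simon \cite{FGS} proved a second order Boltzmann-Gibbs principle for an exclusion process with a slow bond without inverting the generator in any box. The function to be replaced is telescoped along boxes of increasing size. The terms which are exchange gradients are charged to the Dirichlet form of the bonds they actually use, and what is left is estimated in $L^2$. This was later applied to gradient systems with degenerate rates in \cite{BGS}. We take up their aim of avoiding the spectral gap for a different replacement, that of a non-gradient current by the gradient of the density.

As in Varadhan's argument, we localize a function $V$ by taking its conditional expectation on a finite set $S$. This produces a term on the boundary of $S$, and it is in the estimate of this term that the spectral gap is normally used. We avoid the gap in two steps. First, we give $S$ a macroscopic size, so that the $L^2$ bound on $V$ provided by the resolvent equation has the required order. Second, we let $S$ grow at random, as in the Eden-Richardson model \cite{Ric}. The boundary terms then become the increments of one martingale, and their squares telescope. This last estimate holds for any measure and any rates.

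We do not treat the critical point, nor the hydrodynamic limit out of equilibrium.

The paper is organized as follows. Section \ref{sec:model} contains the model and the hypotheses, and Section \ref{sec:results} the results. In Section \ref{sec:elements} we collect some static and martingale estimates. The convergence to the OU process is deduced from the Boltzmann-Gibbs principle in Section \ref{sec:proof}, and the principle itself is proved in Section \ref{sec:BG}. In Section \ref{sec:aux} we check the hypotheses for the two examples.

\section{Notations and definitions}\label{sec:model}

\subsection{The model}
Let $d\ge1$ and $\Omega=\{0,1\}^{\Z^d}$. We write $|x|$ for the supremum norm and $\Lambda_m=\{x\in\Z^d:|x|\le m\}$. The $\sigma$-field generated by $\{\eta(x):x\in A\}$ is $\mc F_A$, and a function is local if it is $\mc F_A$-measurable for a finite $A$. Translations act by $\tau_xf(\eta)=f(\eta(x+\cdot))$. Let $\eta^{x,y}$ be the configuration $\eta$ with the values at $x$ and $y$ exchanged, and set $\nabla_{z,i}f(\eta)=f(\eta^{z,z+e_i})-f(\eta)$. Given local functions $c_1,\dots,c_d\ge0$, we consider the Markov process $\{\eta_t\}_{t\ge0}$ with generator
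\[
\mc Lf=\sum_{z\in\Z^d}\sum_{i=1}^d(\tau_zc_i)\,\nabla_{z,i}f .
\]
The local functions form a core for $\mc L$, see \cite{Lig}.

\subsection{Invariant measures and hypotheses}
Let $\mu$ be a translation invariant Gibbs measure for a real-valued, translation invariant interaction of finite range. We assume \emph{detailed balance}: for each $i$, the measure $c_i\,d\mu$ is invariant under $\eta\mapsto\eta^{0,e_i}$. The process is always started from $\mu$, so it is stationary and reversible. We denote by $E$ the expectation and by $\|\cdot\|$ the norm of $L^2(\mu)$, and we put
\[
\rho=E[\eta(0)],\qquad V_A=E[V\,|\,\mc F_A].
\]

Fix $r\ge1$ larger than the range of the interaction plus one, and such that the $c_i$ are $\mc F_{\Lambda_r}$-measurable. Let $B_z=z+\Lambda_r$. Let $\delta_zV(\eta)$ be the value of $V$ when $\eta(z)$ is set to $1$, minus its value when $\eta(z)$ is set to $0$. An exchange across $\{z,z+e_i\}$, or a flip at $z$, changes $\mu$ by a bounded $\mc F_{B_z}$-measurable density. Consequently
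\begin{equation}\label{eq:comm}
\nabla_{z,i}(V_A)=(\nabla_{z,i}V)_A,\qquad \delta_z(V_A)=(\delta_zV)_A,\qquad\text{whenever }B_z\subset A.
\end{equation}

We make two hypotheses.

\smallskip
\noindent\textbf{(M) Mixing on average.} There are $C,c>0$ with the following property. If $A,B,K\subset\Z^d$ are finite, $f$ is $\mc F_{A\cup K}$-measurable, $g$ is $\mc F_{B\cup K}$-measurable, and $|f|,|g|\le1$, then
\[
E\big|\Cov(f,g\,|\,\mc F_K)\big|\le C\,|A|\,|B|\,e^{-c\,\mathrm{dist}(A,B)}.
\]

\noindent\textbf{(C) Connectivity.} Let $\mc G_{m,i}$ be the event that $\eta^{0,e_i}$ can be reached from $\eta$ by a finite, possibly empty, sequence of exchanges of positive rate across bonds $\{z,z+e_j\}$ with $B_z\subset\Lambda_m$. Then $m^d\mu(\mc G_{m,i}^c)\to0$ as $m\to\infty$, for each $i$.

\smallskip
In (M) the configuration on $K$ is sampled from $\mu$, so nothing is required of atypical boundary conditions. This is why (M) is compatible with phase coexistence.

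For local functions we set
\[
\lla f,g\rra=\sum_{x\in\Z^d}\Cov(f,\tau_xg),\qquad [f]^2=\sum_{x\in\Z^d}|\Cov(f,\tau_xf)|.
\]
Both sums converge by (M). Let $\mc H$ be the Hilbert space obtained from $\lla\cdot,\cdot\rra$ by quotient and completion. The compressibility is $\chi=\lla\eta(0),\eta(0)\rra$. It is positive, as one sees by conditioning on the configuration outside a sparse sublattice.

\subsection{The diffusion matrix}
Let $\mc W$ be the Hilbert space of $w=(w_1,\dots,w_d)\in L^2(\mu)^d$ with the scalar product
\[
\langle w,w'\rangle=\frac12\sum_{i=1}^dE[c_i\,w_iw_i'],
\]
modulo null elements. Its norm is $\|\cdot\|_{\mc W}$. If $B_0\subset A$, then $w\mapsto w_A$ is an orthogonal projection in $\mc W$. For $V\in L^2(\mu)$ we define
\[
\dd_zV=\big(\tau_{-z}\nabla_{z,i}V\big)_{1\le i\le d}\in\mc W,\qquad\text{so that}\quad \|\dd_zV\|_{\mc W}\le C\|V\|.
\]
The Dirichlet form of $\mc L$ is $\mc D(V)=\sum_z\|\dd_zV\|_{\mc W}^2$. Its domain $\mathfrak D$ is the closure of the local functions for the norm $(\|V\|^2+\mc D(V))^{1/2}$.

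For a local $f$, let $\dd f=\sum_z\dd_zf$, and let $\mc E$ be the closure in $\mc W$ of the set of all such $\dd f$. Thus $w\in\mc E^\perp$ if and only if
\begin{equation}\label{eq:divfree}
\sum_{z\in\Z^d}\langle\dd_zf,w\rangle=0\qquad\text{for every local }f.
\end{equation}
Let $\alpha^j\in\mc W$ have $j$-th component $\eta(0)-\eta(e_j)$ and all other components zero.

\begin{definition}
The diffusion matrix is the symmetric matrix $D$ given by the variational Green-Kubo formula \cite[Proposition II.2.2]{Spohn}:
\[
q\cdot Dq=\frac1\chi\,\inf_{f\ \mathrm{local}}\Big\|\sum_{j}q_j\alpha^j+\dd f\Big\|_{\mc W}^2,\qquad q\in\R^d .
\]
We write $\mc A=\sum_{i,j}D_{ij}\partial_i\partial_j$.
\end{definition}

If $w^j$ is the projection of $\alpha^j$ on $\mc E^\perp$, then
\begin{equation}\label{eq:D}
\chi D_{ij}=\langle w^i,w^j\rangle=\langle\alpha^i,w^j\rangle .
\end{equation}

\subsection{Rescaled fields}
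For $\psi\in L^2(\R^d)$ and $x\in\Z^d$, let $\psi_\eps(x)$ be the mean of $\psi$ on the cube $\eps x+[0,\eps)^d$. For a local $f$ we set
\[
Y_\eps(f,\psi)=\eps^{d/2}\sum_{x\in\Z^d}\psi_\eps(x)\,(\tau_xf-E[f]),\qquad Y_\eps(\psi)=Y_\eps(\eta(0),\psi).
\]
The rescaled gradient of $V\in\mathfrak D$ is the element of $L^2(\R^d;\mc W)$ given by
\[
\Gamma_\eps V(u)=\eps^{-1-d/2}\,\dd_{\lfloor u/\eps\rfloor}V,\qquad\text{so that}\quad\|\Gamma_\eps V\|_2^2=\eps^{-2}\mc D(V).
\]
Here $\|\cdot\|_2$ is the norm of $L^2(\R^d)$ or of $L^2(\R^d;\mc W)$. The Schwartz space on $\R^d$ is denoted by $\mc S$. Constants $C,c>0$ may depend on the model and on the functions held fixed, but not on $\eps$ or on the sizes of the boxes.

\section{Statement of the main results}\label{sec:results}

\subsection{Boltzmann-Gibbs principle}
We state the principle in dual form, in the spirit of two-scale convergence \cite{All}.

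\begin{theorem}[Boltzmann-Gibbs principle]\label{thm:BG}
Assume \textup{(M)} and \textup{(C)}. Along a sequence $\eps\to0$, let $V_\eps\in\mathfrak D$ be such that $\|V_\eps\|+\|\Gamma_\eps V_\eps\|_2$ is bounded. Suppose that $\Gamma_\eps V_\eps$ converges weakly to $\xi$ in $L^2(\R^d;\mc W)$, and that for some $G\in L^2(\R^d)$
\[
E[V_\eps Y_\eps(\psi)]\longrightarrow\chi\int G\psi\,du\qquad\text{for all }\psi\in L^2(\R^d).
\]
Then, for every $w\in\mc E^\perp$ and $\psi\in\mc S$,
\begin{equation}\label{eq:BG}
\int\psi(u)\,\langle\xi(u),w\rangle\,du=-\sum_{j=1}^d\langle\alpha^j,w\rangle\int G\,\partial_j\psi\,du .
\end{equation}
\end{theorem}

For $w=w^j$, the left side of \eqref{eq:BG} is the limit of the pairing of $V_\eps$ with the corrected microscopic current. By \eqref{eq:D}, the right side is the limit of its pairing with $-Y_\eps(\sum_iD_{ij}\partial_i\psi)$. The current can therefore be replaced by the gradient of the density.

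\subsection{The Ornstein-Uhlenbeck process}
We recall the following characterization, see \cite{HS} and \cite[Chapter 11]{KL}. There is a unique law on $\mc C([0,T],\mc S')$ under which $\mc Y_0$ is a white noise of variance $\chi$ and, for each $G\in\mc S$,
\begin{equation}\label{eq:MP}
\mc N_t(G)=\mc Y_t(G)-\mc Y_0(G)-\int_0^t\mc Y_s(\mc AG)\,ds
\end{equation}
is a Brownian motion, in the filtration of $\mc Y$, of variance $2\chi\,t\int\nabla G\cdot D\nabla G\,du$. Under this law $\mc Y$ is stationary, centered and Gaussian, with
\begin{equation}\label{eq:cov}
E[\mc Y_t(\varphi)\mc Y_s(\psi)]=\chi\int\varphi\;e^{|t-s|\mc A}\psi\,du .
\end{equation}
We call it the OU process of characteristics $\chi$ and $D$.

\subsection{The density fluctuation field}
For $\psi\in\mc S$, let $\mc Y^\eps_t(\psi)=Y_\eps(\psi)(\eta_{t\eps^{-2}})$.

\begin{theorem}[Equilibrium fluctuations]\label{thm:main}
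Assume \textup{(M)} and \textup{(C)}. For every $T>0$, as $\eps\to0$, the process $\{\mc Y^\eps_t\}_{t\in[0,T]}$ converges in law, in the Skorokhod space of $\mc S'$-valued paths, to the OU process of characteristics $\chi$ and $D$. Its covariances converge to \eqref{eq:cov}.
\end{theorem}

Let $\mu^\pm_{\beta,h}$ be the plus and minus states of the nearest neighbour ferromagnetic Ising model with spins $2\eta(x)-1$, inverse temperature $\beta$ and field $h$. Let $\beta_c$ be the critical value of $\beta$.

\begin{theorem}[Kawasaki dynamics]\label{thm:ising}
Let $d\ge1$, $(\beta,h)\ne(\beta_c,0)$, and let $\mu$ be $\mu^+_{\beta,h}$ or $\mu^-_{\beta,h}$. Let the $c_i$ be any local rates that satisfy detailed balance and are positive when $\eta(0)\ne\eta(e_i)$. Then the conclusions of Theorem \ref{thm:main} hold.
\end{theorem}

In the Kob-Andersen model of parameter $k$, the exchange across a bond has rate $1$ if each of its two endpoints has at least $k-1$ empty neighbours outside the bond. Otherwise it has rate $0$.

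\begin{theorem}[Kob-Andersen model]\label{thm:KA}
Let $2\le k\le d$, and let $\mu$ be the Bernoulli product measure of density $\rho\in(0,1)$. Then the conclusions of Theorem \ref{thm:main} hold for the Kob-Andersen model of parameter $k$.
\end{theorem}

We never use that $D$ is non-degenerate. Positive lower bounds on $D$ in the two examples are given in \cite{SY} and \cite{Sha}.

\section{Elements of proof}\label{sec:elements}

\subsection{Static estimates}

\begin{lemma}\label{lem:static}
Assume \textup{(M)}. Let $f,g$ be local and $\varphi,\psi\in L^2(\R^d)$.
\begin{enumerate}[(i)]
\item $\|Y_\eps(f,\psi)\|\le[f]\,\|\psi\|_2$, and $E[Y_\eps(f,\psi)Y_\eps(g,\varphi)]\to\lla f,g\rra\int\psi\varphi\,du$.
\item If $h$ is $\mc F_{\Lambda_m}$-measurable and $|h|\le1$, then $[h]^2\le Cm^d\Var(h)+Ce^{-cm}$.
\item For $m$ large and $K\subset\Lambda_m$, the function $g_{K\cup\Lambda_m^c}$ is $\mc F_{\Lambda_{m+r}}$-measurable, and $\|g_{K\cup\Lambda_m^c}-g_K\|\le Ce^{-cm}$ uniformly in $K$.
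\item For $m$ large, $\|Y_\eps(g_A-g_{A\cap\Lambda_m},\psi)\|\le Ce^{-cm}\|\psi\|_2$ uniformly over finite sets $A$.
\item If $\psi\in\mc S$, then $Y_\eps(\psi)$ converges in law, with all its moments, to a centered Gaussian variable of variance $\chi\|\psi\|_2^2$.
\item If $E[f]=E[g]=0$, then $f\,\tau_yg\to0$ weakly in $\mc H$ as $|y|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), expand the covariance. For fixed $y$, the sum $\eps^d\sum_x\psi_\eps(x)\varphi_\eps(x+y)$ is bounded by $\|\psi\|_2\|\varphi\|_2$ and tends to $\int\psi\varphi\,du$. For (ii), bound $|\Cov(h,\tau_xh)|$ by $\Var(h)$ when $|x|\le4m$, and use (M) with $K=\emptyset$ otherwise.

For (iii), let $u=g_{K\cup\Lambda_m^c}$. By the Markov property, $u$ depends only on the sites of $K$ and of the shell $\Lambda_{m+r}\setminus\Lambda_m$. Since $\|u-g_K\|^2=E[\Cov(g,u\,|\,\mc F_K)]$, the bound follows from (M).

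For (iv), take $K=A\cap\Lambda_m$ in (iii). The function $h_m=g_{A\cap\Lambda_{m+1}}-g_{A\cap\Lambda_m}$ is a conditional expectation of $u-g_K$. Hence $\|h_m\|\le Ce^{-cm}$, and $[h_m]\le Ce^{-cm}$ by (ii). Now apply (i) to each $h_n$, $n\ge m$, and sum.

A set $X$ of $n$ points can be split in two groups at distance at least $\mathrm{diam}(X)/n$. A joint cumulant is a polynomial in the moments, and it vanishes when the moments factorize over the two groups. So, by (M), the joint cumulant of $n$ fixed local functions translated to the points of $X$ is at most $C_ne^{-c_n\mathrm{diam}(X)}$ in absolute value. The $n$-th cumulant of $Y_\eps(\psi)$ is therefore $O(\eps^{d(n/2-1)})$, which gives (v).

For (vi), condition (M) shows that $[f\tau_yg]$ is bounded uniformly in $y$. If $v$ is local, $\lla f\tau_yg,v\rra$ is a sum over $x$ of third cumulants bounded by $Ce^{-c\max(|x|,|y|)}$, so it tends to zero.
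\end{proof}

\subsection{Corrected fields}
Given $G\in\mc S$ and local functions $\mathbf f=(f_1,\dots,f_d)$, we set
\begin{equation}\label{eq:W}
W_\eps=Y_\eps(G)+\eps\sum_{j=1}^dY_\eps(f_j,\partial_jG).
\end{equation}
This is a series of local functions with rapidly decreasing coefficients, so it belongs to the domain of $\mc L$. The $i$-th component of $\dd_zY_\eps(G)$ is
\[
\eps^{d/2}\big(G_\eps(z+e_i)-G_\eps(z)\big)\big(\eta(0)-\eta(e_i)\big),
\]
and $\dd_z\tau_xf=\dd_{z-x}f$. A Taylor expansion then gives
\begin{equation}\label{eq:gradW}
\Gamma_\eps W_\eps\longrightarrow\sum_{j=1}^d\partial_jG\;(\alpha^j+\dd f_j)\qquad\text{strongly in }L^2(\R^d;\mc W).
\end{equation}

\subsection{Martingales and quadratic variation}
For $V$ in the domain of $\mc L$ in $L^2(\mu)$, the Dynkin martingale
\[
M^\eps_t(V)=V(\eta_{t\eps^{-2}})-V(\eta_0)-\eps^{-2}\int_0^t\mc LV(\eta_{s\eps^{-2}})\,ds
\]
satisfies
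\begin{equation}\label{eq:Mvar}
E[M^\eps_t(V)^2]=2t\,\|\Gamma_\eps V\|_2^2.
\end{equation}

\begin{lemma}\label{lem:mart}
Let $\sigma_{\mathbf f}^2=2\|\sum_j\partial_jG\,(\alpha^j+\dd f_j)\|_2^2$. Then $M^\eps=M^\eps(W_\eps)$ converges in law to a Brownian motion of variance $\sigma_{\mathbf f}^2t$. Moreover, let $s<t$ and $\theta\in\R$, and let $Z_\eps$ be bounded by $1$ and measurable with respect to the process up to time $s\eps^{-2}$. Then
\begin{equation}\label{eq:condCLT}
E\Big[Z_\eps\Big(e^{\mathrm i\theta(M^\eps_t-M^\eps_s)}-e^{-\theta^2\sigma_{\mathbf f}^2(t-s)/2}\Big)\Big]\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
The jumps of $M^\eps$ are $O(\eps^{1+d/2})$. Its predictable quadratic variation is $\int_0^tQ_\eps(\eta_{s\eps^{-2}})\,ds$, where
\[
Q_\eps=\eps^{-2}\sum_{z,i}(\tau_zc_i)(\nabla_{z,i}W_\eps)^2.
\]
The term of index $z$ depends on a fixed neighbourhood of $z$ and is at most $C\eps^d(1+|\eps z|)^{-d-1}$. So $Q_\eps$ is bounded, and $\Var(Q_\eps)\to0$ by (M). By \eqref{eq:gradW}, $E[Q_\eps]\to\sigma_{\mathbf f}^2$. The first claim follows from the martingale central limit theorem \cite[Theorem 7.1.4]{EK}. By It\^o's formula, $m_\eps(t)=E[Z_\eps e^{\mathrm i\theta(M^\eps_t-M^\eps_s)}]$ satisfies
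\[
m_\eps(t)=m_\eps(s)-\frac{\theta^2\sigma_{\mathbf f}^2}{2}\int_s^tm_\eps(u)\,du+o(1),
\]
uniformly for bounded $t$. Gronwall's lemma gives \eqref{eq:condCLT}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In this section we take Theorem \ref{thm:BG} for granted.

\subsection{The resolvent equation}
Fix $G\in\mc S$. Let $\varphi=G-\mc AG$ and
\[
U_\eps=(1-\eps^{-2}\mc L)^{-1}Y_\eps(\varphi).
\]
We measure the quality of the correctors by $\omega(\mathbf f)=\max_j\|\alpha^j+\dd f_j-w^j\|_{\mc W}$. By the definition of $w^j$, the infimum of $\omega(\mathbf f)$ over $\mathbf f$ is zero.

\begin{proposition}\label{prop:res}
With $W_\eps$ as in \eqref{eq:W}, and $C$ independent of $\mathbf f$,
\[
\limsup_{\eps\to0}\Big\{\|U_\eps-W_\eps\|^2+\|\Gamma_\eps(U_\eps-W_\eps)\|_2^2\Big\}\le C\,\omega(\mathbf f)^2 .
\]
In particular, $\|U_\eps-Y_\eps(G)\|\to0$.
\end{proposition}

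\begin{proof}
Let $V_\eps=U_\eps-W_\eps$, and let $\mathfrak e_\eps$ be the quantity in braces. Testing the resolvent equation against $V_\eps$, we get
\begin{equation}\label{eq:energy}
\mathfrak e_\eps=E\big[V_\eps\,(Y_\eps(\varphi)-W_\eps)\big]-\int\langle\Gamma_\eps W_\eps,\Gamma_\eps V_\eps\rangle\,du .
\end{equation}
Hence $\mathfrak e_\eps$ is bounded. Choose a sequence along which $\mathfrak e_\eps$ tends to its upper limit $\mathfrak e$. By weak compactness and Lemma \ref{lem:static}(i), we may assume that $V_\eps$ satisfies the hypotheses of Theorem \ref{thm:BG}, with limits $\widetilde G$ and $\xi$. Note that $\|\xi\|_2^2\le\mathfrak e$. Since $\|W_\eps-Y_\eps(G)\|=O(\eps)$, we obtain from \eqref{eq:energy} and \eqref{eq:gradW} that
\[
\mathfrak e=-\chi\int\widetilde G\,\mc AG\,du-\sum_j\int\partial_jG\,\langle\xi,\alpha^j+\dd f_j\rangle\,du .
\]
On the other hand, \eqref{eq:BG} and \eqref{eq:D} give
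\[
\sum_j\int\partial_jG\,\langle\xi,w^j\rangle\,du=-\chi\int\widetilde G\,\mc AG\,du .
\]
Therefore $\mathfrak e\le C\omega(\mathbf f)\|\xi\|_2\le C\omega(\mathbf f)\sqrt{\mathfrak e}$, which is the first claim. The second follows because $\|U_\eps-Y_\eps(G)\|$ does not depend on $\mathbf f$.
\end{proof}

\subsection{Tightness}
By Mitoma's criterion \cite{Mit}, it suffices to consider $\mc Y^\eps_\cdot(G)$ for a fixed $G\in\mc S$. The initial values are tight by Lemma \ref{lem:static}(v). Let $M^\eps=M^\eps(Y_\eps(G))$, and let $\widehat M^\eps$ be the same functional of the process reversed from the macroscopic time $T$. The forward-backward decomposition of \cite{LZ} reads
\[
\mc Y^\eps_t(G)-\mc Y^\eps_0(G)=\tfrac12\big(M^\eps_t+\widehat M^\eps_{T-t}-\widehat M^\eps_T\big),
\]
up to the convention at jump times, which contributes $O(\eps^{1+d/2})$. By reversibility and Lemma \ref{lem:mart} with $\mathbf f=0$, each of the two martingales converges to a Brownian motion. So $\mc Y^\eps$ is tight and its limit points have continuous paths.

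\subsection{Characterization of limit points}
Let $\mc Y$ be a limit point. By Lemma \ref{lem:static}(v), $\mc Y_0$ is a white noise of variance $\chi$. Let $\mc N^\eps_t(G)$ be the expression \eqref{eq:MP} computed for $\mc Y^\eps$.

We have $\eps^{-2}\mc LU_\eps=U_\eps-Y_\eps(\varphi)$. By Proposition \ref{prop:res}, this differs from $Y_\eps(\mc AG)$ by $o(1)$ in $L^2(\mu)$. By stationarity, $\mc N^\eps_t(G)-M^\eps_t(U_\eps)$ then tends to zero in $L^2$. Using \eqref{eq:Mvar} and Proposition \ref{prop:res} again,
\[
\limsup_{\eps\to0}E\Big[\big(\mc N^\eps_t(G)-M^\eps_t(W_\eps)\big)^2\Big]\le Ct\,\omega(\mathbf f)^2 .
\]
As $\omega(\mathbf f)\to0$, by \eqref{eq:D}, $\sigma_{\mathbf f}^2$ tends to $\sigma^2=2\chi\int\nabla G\cdot D\nabla G\,du$. So \eqref{eq:condCLT} holds with $\mc N^\eps(G)$ and $\sigma^2$ in place of $M^\eps$ and $\sigma_{\mathbf f}^2$.

Take for $Z_\eps$ a bounded continuous function of finitely many variables $\mc Y^\eps_{s_l}(\psi_l)$ with $s_l\le s$, and pass to the limit. We find that $\mc N_t(G)-\mc N_s(G)$ is centered Gaussian of variance $\sigma^2(t-s)$, and independent of the past of $\mc Y$ up to time $s$. Hence $\mc Y$ is the OU process. The covariances converge because the fourth moments are bounded, by Lemma \ref{lem:static}(v). \qed

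\section{Proof of the Boltzmann-Gibbs principle}\label{sec:BG}

The proof has the following structure.
\begin{itemize}
\item In Subsection \ref{ssec:one} we show that, tested against $V_\eps$, any local function can be replaced by a multiple of the density.
\item In Subsections \ref{ssec:grow} and \ref{ssec:dec} we localize $V_\eps$ on a growing set and obtain an identity between a gradient term and a boundary term.
\item In Subsections \ref{ssec:grad} and \ref{ssec:bdry} we treat these terms, with the Dirichlet form and with the $L^2$ norm respectively.
\end{itemize}

\subsection{Replacement of local functions}\label{ssec:one}
If $w\in\mc W$ has local components, there is a centered local function $\dd_0^*w$ such that $E[V\,\dd_0^*w]=\langle\dd_0V,w\rangle$ for all $V$. Let $\mc R$ be the linear space formed by these functions. Since exchanges conserve the number of particles, $\mc R$ is orthogonal to $\eta(0)$ in $\mc H$.

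\begin{proposition}\label{prop:erg}
The closure of $\mc R$ in $\mc H$ is the orthogonal complement of $\eta(0)$.
\end{proposition}

\begin{proof}
Let $\ell$ be a continuous linear functional on $\mc H$ that vanishes on $\mc R$. We show that it is a multiple of $\ell_0=\lla\eta(0),\cdot\rra$.

For each finite $A$, there is a unique $\mc F_A$-measurable $\Xi^A$ such that $\ell(f)=E[\Xi^Af]$ for all $\mc F_A$-measurable $f$. We have $(\Xi^{A'})_A=\Xi^A$ for $A\subset A'$. Since $\tau_xf=f$ in $\mc H$, we also have $\Xi^{A+x}=\tau_x\Xi^A$. If $B_0\subset A$, then $\|\dd_0\Xi^A\|_{\mc W}^2=\ell(\dd_0^*\dd_0\Xi^A)=0$. By translation, $\Xi^A$ is invariant under every exchange of positive rate across a bond $\{z,z+e_i\}$ with $B_z\subset A$.

\emph{Step 1: removing the constraints.} Let $B_0\subset A\subset\Lambda_m$, and let $h$ be $\mc F_A$-measurable. The function $\nabla_{0,i}\Xi^{\Lambda_m}$ vanishes on $\mc G_{m,i}$. By \eqref{eq:comm},
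\[
E[h\,\nabla_{0,i}\Xi^A]=E\big[h\,\mathbf 1_{\mc G_{m,i}^c}\nabla_{0,i}\Xi^{\Lambda_m}\big]=\ell(g_m),\qquad g_m=\nabla_{0,i}^*\big(h\,\mathbf 1_{\mc G^c_{m,i}}\big),
\]
where the star denotes the adjoint in $L^2(\mu)$. By detailed balance, the event $\mc G_{m,i}$ is invariant under $\eta\mapsto\eta^{0,e_i}$. So $g_m$ vanishes on $\mc G_{m,i}$. It is also $\mc F_{\Lambda_m}$-measurable and bounded uniformly in $m$. By (C) and Lemma \ref{lem:static}(ii), $[g_m]\to0$. Thus $\nabla_{z,i}\Xi^A=0$ whenever $B_z\subset A$, whatever the rate.

\emph{Step 2: moving a particle away.} As in the one-block estimate of \cite{FGS}, we transport an occupation variable along a chain of exchanges. Let $H=(1-\eta(0))h$ with $h$ local. Let $y$ be far from the support of $H$, and let $A$ be a large enough cube. By Step 1, $\Xi^A$ is invariant under $\eta\mapsto\eta^{0,y}$. Hence $\delta_0\Xi^A=\delta_y\Xi^A$ on $\{\eta(0)=\eta(y)=0\}$. We multiply by $H\,(1-\eta(y))$ and integrate. The operator $\delta_x^*$ commutes with multiplication by functions that do not depend on $\eta(x)$, so
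\[
\ell\big((1-\eta(y))\,\delta_0^*H\big)=\ell\big(H\,\tau_y\gamma\big),\qquad\text{where }\gamma=\delta_0^*(1-\eta(0)).
\]
The functions $\delta_0^*H$ and $\gamma$ are local and centered. Letting $|y|\to\infty$ and using Lemma \ref{lem:static}(vi), we get
\[
\ell(\delta_0^*H)=\lambda\,E[H],\qquad\lambda=\frac{\ell(\gamma)}{1-\rho}.
\]
The functional $\ell_0$ also vanishes on $\mc R$, and $\ell_0(\delta_0^*H)=\sum_xE[H\,\delta_0\eta(x)]=E[H]$. Replacing $\ell$ by $\ell-\lambda\ell_0$, we may assume that $\lambda=0$, and we must show that $\ell=0$.

For $B_0\subset A$ we now have $E[(1-\eta(0))\,h\,\delta_0\Xi^A]=0$ for every $\mc F_A$-measurable $h$. As $\delta_0\Xi^A$ does not depend on $\eta(0)$, it vanishes. By translation, $\delta_z\Xi^A=0$ whenever $B_z\subset A$.

\emph{Step 3: conclusion.} Let $f$ be local and $m$ large. By Step 2, $\Xi^{\Lambda_{m+r}}$ is $\mc F_{\Lambda_m^c}$-measurable. Hence $\ell(f)=\ell(f_{\Lambda_m^c})$. By Lemma \ref{lem:static}(iii) with $K=\emptyset$, and by (ii), $[f_{\Lambda_m^c}]\to0$. So $\ell(f)=0$.
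\end{proof}

We say that a bounded sequence $X_\eps\in L^2(\mu)$ is \emph{weakly null} if $E[X_\eps Y_\eps(f,\psi)]\to0$ for all local $f$ and all $\psi\in L^2(\R^d)$.

\begin{corollary}\label{cor:null}
Under the hypotheses of Theorem \ref{thm:BG}, $V_\eps-Y_\eps(G)$ is weakly null.
\end{corollary}

\begin{proof}
Let $X_\eps=V_\eps-Y_\eps(G)$. For $f=\eta(0)$ the required convergence holds by the choice of $G$. For $f=\dd_0^*w\in\mc R$ we have
\[
E[V_\eps Y_\eps(f,\psi)]=\eps\int\psi\,\langle\Gamma_\eps V_\eps,w\rangle\,du\longrightarrow0,
\]
and $E[Y_\eps(G)Y_\eps(f,\psi)]\to0$ because $\lla\eta(0),f\rra=0$. For any local $f$, Lemma \ref{lem:static}(i) gives $\limsup|E[X_\eps Y_\eps(f,\psi)]|\le C\lla f,f\rra^{1/2}$. We conclude by Proposition \ref{prop:erg}.
\end{proof}

\subsection{The growing set}\label{ssec:grow}
For a finite $S\subset\Z^d$, let
\[
N(S)=\{y:B_y\cap S\ne\emptyset\},\qquad\partial S=\{y\in N(S):B_y\not\subset S\}.
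\]
We attach independent Poisson clocks of rate one to the sites of $\Z^d$, and start from $S_0=\{0\}$. When the clock at $y$ rings and $y\in N(S_{t-})$, we add $B_y$ to the set. So $S_t$ jumps from $S$ to $S\cup B_y$ at rate one for each $y\in\partial S$. This process is independent of the lattice gas, and we write $\mathbf P$, $\mathbf E$ for its law. Given $R\in\mathbb N$, let $\zeta$ be the first time at which $S_t\not\subset\Lambda_R$. We define
\[
\pi(S)=\mathbf E\int_0^\zeta\mathbf 1\{S_t=S\}\,dt\quad(S\subset\Lambda_R),\qquad Z=\sum_S\pi(S)\,|N(S)|.
\]

\begin{lemma}\label{lem:grow}
For all large $R$, all $V\in L^2(\mu)$ and all $x\in\Z^d$,
\begin{gather}
\sum_S\pi(S)\sum_{y\in\partial S}\big\|V_{(S\cup B_y)+x}-V_{S+x}\big\|^2\le\|V\|^2,\label{eq:tele}\\
\sum_S\pi(S)\,|\partial S|\le CR^d,\qquad\qquad Z\ge cR^{d+1}.\label{eq:size}
\end{gather}
\end{lemma}

\begin{proof}
Up to time $\zeta$, the set $S_t$ is a strictly increasing chain on a finite state space. For any set function $F$, Dynkin's formula gives
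\[
\mathbf E[F(S_\zeta)]-F(S_0)=\sum_S\pi(S)\sum_{y\in\partial S}\big(F(S\cup B_y)-F(S)\big).
\]
We take $F(S)=\|V_{S+x}\|^2$. Since $\|V_{A'}\|^2-\|V_A\|^2=\|V_{A'}-V_A\|^2$ for $A\subset A'$, we obtain \eqref{eq:tele}. The choice $F(S)=|S|$ gives the first bound in \eqref{eq:size}, because $S_\zeta\subset\Lambda_{R+2r}$.

Let $n=\lceil R/(2r)\rceil$. If $\zeta\le t$, there are sites $z_1,\dots,z_n$, with $|z_1|\le r$ and $|z_{l+1}-z_l|\le2r$, whose clocks ring at increasing times in $[0,t]$. So
\[
\mathbf P(\zeta\le t)\le(4r+1)^{dn}\,t^n/n!\,.
\]
This is at most $1/4$ for $t=c_0R$, if $c_0$ is small. Next, following a nearest neighbour path from $0$ to $z$, we see that $z$ is covered after a time of mean at most $d|z|$. Hence, for $c_0R/2\le t\le c_0R$ and $d|z|\le c_0R/8$, we have $\mathbf P(z\in S_t,\ \zeta>t)\ge1/2$. We sum over these $z$ and integrate over these $t$. Since $S\subset N(S)$, the bound on $Z$ follows.
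\end{proof}

\subsection{Decomposition}\label{ssec:dec}
Fix $w\in\mc E^\perp$, $\psi\in\mc S$ and $a>0$, and take $R=\lfloor a/\eps\rfloor$. For $y\in N(S)$ we write
\[
S^y=(S-y)\cup B_0,\qquad\Delta^x_{S,y}V=V_{(S\cup B_y)+x}-V_{S+x}.
\]
Note that $\Delta^x_{S,y}V=0$ unless $y\in\partial S$.

Let $V\in\mathfrak D$. The function $V_{S+x}$ is local, and $\dd_{x+y}V_{S+x}=0$ unless $y\in N(S)$. For $y\in N(S)$, by \eqref{eq:comm},
\[
\dd_{x+y}V_{S+x}=(\dd_{x+y}V)_{S^y}-\dd_{x+y}\Delta^x_{S,y}V .
\]
Therefore \eqref{eq:divfree}, applied to $V_{S+x}$, reads
\[
\sum_{y\in N(S)}\langle\dd_{x+y}V,\,w_{S^y}\rangle=\sum_{y\in\partial S}\langle\dd_{x+y}\Delta^x_{S,y}V,\,w\rangle .
\]
We multiply by $\eps^{d/2-1}Z^{-1}\pi(S)\psi_\eps(x)$ and sum over $S$ and $x$. The result is
\begin{equation}\label{eq:id}
\int\langle\Gamma_\eps V(u),\Psi_\eps(u)\rangle\,du=\mc B_\eps(V,w),
\end{equation}
where
\begin{align*}
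\Psi_\eps(u)&=\frac1Z\sum_S\pi(S)\sum_{y\in N(S)}\psi(u-\eps y)\,w_{S^y},\\
\mc B_\eps(V,w)&=\frac{\eps^{d/2-1}}{Z}\sum_{x}\psi_\eps(x)\sum_S\pi(S)\sum_{y\in\partial S}\langle\dd_{x+y}\Delta^x_{S,y}V,\,w\rangle .
\end{align*}

\subsection{Estimate of the gradient term}\label{ssec:grad}
Let $\kappa_\eps$ be the law of $\eps y$ when the pair $(S,y)$, with $y\in N(S)$, has probability $\pi(S)/Z$. For small $\eps$ it is supported in $[-2a,2a]^d$. Passing to a subsequence, we may assume that $\kappa_\eps$ converges weakly to a probability measure $\kappa$ on this cube. We set $\psi^a=\psi*\kappa$.

\begin{lemma}\label{lem:grad}
$\Psi_\eps\to\psi^aw$ strongly in $L^2(\R^d;\mc W)$.
\end{lemma}

\begin{proof}
Fix $m\ge r$. If $y+\Lambda_m\subset S$, then $\|w-w_{S^y}\|_{\mc W}\le\|w-w_{\Lambda_m}\|_{\mc W}$. If $y\in N(S)$ and $y+\Lambda_m\not\subset S$, then the cube $y+\Lambda_m$ meets both $S$ and its complement, so it contains a point of $\partial S$. There are at most $|\Lambda_m|\,|\partial S|$ such sites $y$. By \eqref{eq:size},
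\[
\|\Psi_\eps-(\psi*\kappa_\eps)w\|_2\le\|\psi\|_2\Big(\|w-w_{\Lambda_m}\|_{\mc W}+\frac{Cm^d}{R}\|w\|_{\mc W}\Big).
\]
We let $\eps\to0$ and then $m\to\infty$. Finally, $\psi*\kappa_\eps\to\psi^a$ in $L^2(\R^d)$, because translations are continuous in that space.
\end{proof}

\subsection{Estimate of the boundary term}\label{ssec:bdry}
The expression $\mc B_\eps(X,v)$ makes sense for all $X\in L^2(\mu)$ and $v\in\mc W$, and it is bilinear. The next proposition takes the place of the spectral gap.

\begin{proposition}\label{prop:bdry}
For all small $\eps$,
\begin{equation}\label{eq:bdry}
|\mc B_\eps(X,v)|\le C\,a^{-1-d/2}\,\|\psi\|_{L^1}\,\|X\|\,\|v\|_{\mc W}.
\end{equation}
Moreover, if $X_\eps$ is weakly null, then $\mc B_\eps(X_\eps,v)\to0$ for every $v\in\mc W$.
\end{proposition}

\begin{proof}
By the Cauchy-Schwarz inequality and Lemma \ref{lem:grow}, for each $x$,
\[
\sum_S\pi(S)\sum_{y\in\partial S}\|\Delta^x_{S,y}X\|\le CR^{d/2}\|X\|.
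\]
We also have $\sum_x|\psi_\eps(x)|\le\eps^{-d}\|\psi\|_{L^1}$, $Z\ge cR^{d+1}$, and $\|\dd_zh\|_{\mc W}\le C\|h\|$ for every $h$. Together these give the factor $C(\eps R)^{-1-d/2}$, and \eqref{eq:bdry} follows.

For the second claim, by \eqref{eq:bdry}, we may assume that $v$ has local components. Let $g=\dd_0^*v$, so that $\langle\dd_zh,v\rangle=E[h\,\tau_zg]$. Conditional expectations are self-adjoint, hence
\[
\langle\dd_{x+y}\Delta^x_{S,y}X,\,v\rangle=E\big[X\;\tau_{x+y}(g_{S^y}-g_{S-y})\big].
\]
Summing over $x$,
\[
\mc B_\eps(X,v)=\frac1{\eps Z}\sum_S\pi(S)\sum_{y\in\partial S}E\Big[X\,Y_\eps\big(g_{S^y}-g_{S-y},\,\psi(\cdot-\eps y)\big)\Big].
\]
By \eqref{eq:size}, the total weight of this sum is at most $C/a$. It is thus enough to show that
\begin{equation}\label{eq:unif}
\sup_{A\ \mathrm{finite}}\ \sup_{|b|\le2a}\Big|E\big[X_\eps\,Y_\eps(g_A,\psi(\cdot-b))\big]\Big|\longrightarrow0 .
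\end{equation}
By Lemma \ref{lem:static}(iv), replacing $A$ by $A\cap\Lambda_m$ costs at most $Ce^{-cm}$. This leaves finitely many local functions. The translates $\psi(\cdot-b)$, $|b|\le2a$, form a compact subset of $L^2(\R^d)$. By Lemma \ref{lem:static}(i), up to an arbitrarily small error, only finitely many $b$ need to be considered. Each of the remaining terms tends to zero because $X_\eps$ is weakly null. This proves \eqref{eq:unif}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BG}}
Let $F\in\mc S$. We apply \eqref{eq:id} to $V_\eps-Y_\eps(F)$. By \eqref{eq:gradW} with $\mathbf f=0$, its rescaled gradient converges weakly to $\xi-\sum_j\partial_jF\,\alpha^j$. By Lemma \ref{lem:grad} and an integration by parts, the left side of \eqref{eq:id} tends to
\begin{equation}\label{eq:last}
\int\psi^a\,\langle\xi,w\rangle\,du+\sum_j\langle\alpha^j,w\rangle\int F\,\partial_j\psi^a\,du .
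\end{equation}
The right side of \eqref{eq:id} equals
\[
\mc B_\eps\big(V_\eps-Y_\eps(G),w\big)+\mc B_\eps\big(Y_\eps(G-F),w\big).
\]
The first term vanishes in the limit, by Corollary \ref{cor:null} and Proposition \ref{prop:bdry}. By \eqref{eq:bdry}, the second is at most $C_a\|G-F\|_2$ in absolute value, with $C_a$ independent of $F$.

The function $\psi^a$ does not depend on $F$. Letting $F\to G$ in $L^2(\R^d)$, we find that \eqref{eq:last} is zero when $F$ is replaced by $G$. Finally, $\psi^a$ is an average of translates of $\psi$ by vectors of norm at most $2a$. So $\psi^a\to\psi$ in $H^1(\R^d)$ as $a\to0$, and \eqref{eq:BG} follows. \qed

\section{Auxiliary results}\label{sec:aux}

It remains to verify (M) and (C) in the two examples.

\subsection{Proof of Theorem \ref{thm:ising}}
Condition (C) is immediate, since $\mc G_{m,i}=\Omega$ for $m\ge r$. For (M) we use two known facts.
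\begin{itemize}
\item For $(\beta,h)\ne(\beta_c,0)$, we have $0\le\Cov(\eta(x),\eta(y))\le Ce^{-c|x-y|}$ under $\mu^\pm_{\beta,h}$. See \cite{DGR}, which proves the last open case $d\ge3$, $\beta>\beta_c$, $h=0$, and gives references for the others.
\item By the FKG inequality, $\mu$ and $\mu(\cdot\,|\,\mc F_K)$ are positively associated, and $E[\eta(x)\,|\,\mc F_K]$ is an increasing function of $\eta$.
\end{itemize}

We argue as in Newman \cite{New}. Let $f,g$ be as in (M), and put $F=2\sum_{x\in A}\eta(x)$ and $F'=2\sum_{y\in B}\eta(y)$. Once the configuration on $K$ is fixed, the functions $F\pm f$ and $F'\pm g$ are increasing. By positive association,
\[
|\Cov(f,g\,|\,\mc F_K)|\le\Cov(F,F'\,|\,\mc F_K).
\]
Moreover $F_K$ and $F'_K$ are increasing, so
\[
E\big[\Cov(F,F'\,|\,\mc F_K)\big]=\Cov(F,F')-\Cov(F_K,F'_K)\le\Cov(F,F').
\]
The right side is at most $C|A||B|e^{-c\,\mathrm{dist}(A,B)}$, which proves (M). \qed

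\subsection{Proof of Theorem \ref{thm:KA}}
The rates do not depend on the two exchanged variables, so detailed balance holds. Condition (M) is trivial for a product measure. Decreasing $k$ only allows more exchanges, so it suffices to prove (C) for $k=d$. We use the frames of Toninelli, Biroli and Fisher \cite{TBF}, and we include the argument because we need a rate.

Let $Q$ be an $n$-dimensional box with at least two sites on each side. A \emph{$Q$-move} is an exchange across a bond of $Q$ such that each endpoint has at least $n-1$ empty neighbours in $Q$ outside the bond. We say that $Q$ is \emph{framed} if all its faces are empty, and \emph{frameable} if it can be framed by $Q$-moves. A \emph{slice} is an $(n-1)$-dimensional box obtained by fixing one coordinate. We need three facts.

\begin{enumerate}[(a)]
\item \emph{Let $P,P'$ be adjacent parallel slices of $Q$, with $P$ empty. Then every $P'$-move is a $Q$-move. If $P'$ is framed, the contents of $P$ and $P'$ can be interchanged by $Q$-moves that use only the vacancies of $P\cup P'$.}

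The first claim holds because $P$ gives each site of $P'$ one more empty neighbour. For the second, move the particles of $P'$ straight into $P$ in lexicographic order. When the particle at $u$ moves, its $n-1$ neighbours $u-e_i$ in $P'$ are empty. So are the $n-1$ sites of $P$ that face the sites $u+e_i$.

\item \emph{Two framed configurations of $Q$ with the same number of particles are connected by $Q$-moves.}

For $n=1$ there is no constraint. For $n\ge2$, it suffices to exchange two adjacent interior sites. They lie in a common slice $P'$. All the slices parallel to $P'$ are framed, so by (a) we can carry an empty face next to $P'$. We perform the exchange inside $P'$, by (a) and induction on $n$, and then carry the face back.

\item \emph{If $Q$ is frameable, and a frameable slice $P'$ is added along a face of $Q$, then the box $Q\cup P'$ is frameable.}

Indeed, first frame $Q$. By (a), we can then frame $P'$ and interchange it with the adjacent empty face.
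\end{enumerate}

\begin{lemma}\label{lem:frame}
For each $n\ge1$ there are $C,b>0$ such that an $n$-dimensional box with all side lengths in $[l,L]$ fails to be frameable with probability at most $CL^Ce^{-l^b}$.
\end{lemma}

\begin{proof}
For $n=1$, two vacancies are enough to frame the box, and the bound is clear. Assume that it holds in dimension $n-1$.

We first show that every large cube is frameable with probability at least some $p>0$. Require a corner cube of fixed side $l_0$ to be empty, and enlarge it one slice at a time, running cyclically through the $n$ directions. All these slices are frameable except with probability at most $\sum_{j\ge l_0}nC(j+1)^Ce^{-j^b}$, which is less than $1/2$ for $l_0$ large. They are disjoint from the corner cube. By (c), we may take $p=\frac12(1-\rho)^{l_0^n}$.

Now let $Q$ be as in the statement, with $l$ large, and let $s=\lfloor\sqrt l\rfloor$. The box $Q$ contains $s$ disjoint cubes of side $s$. One of them is frameable, except with probability at most $(1-p)^s$. The box also contains at most $nL^{2n}$ boxes of dimension $n-1$ with all sides at least $s$. All of them are frameable, except with probability at most $nL^{2n}\,CL^Ce^{-s^b}$. When both events occur, $Q$ is frameable by (c). The bound follows, with new constants.
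\end{proof}

Take $Q=\Lambda_{m-r}$. Every $Q$-move has positive rate and satisfies the restriction in the definition of $\mc G_{m,i}$. If $Q$ is frameable for both $\eta$ and $\eta^{0,e_i}$, then $\eta\in\mc G_{m,i}$ by (b). Since $\mu$ is invariant under exchanges, Lemma \ref{lem:frame} gives
\[
\mu(\mc G_{m,i}^c)\le Cm^Ce^{-m^b}
\]
for large $m$. This proves (C). \qed

\end{document}
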